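\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\widetilde B}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title[Sharp thresholds for positive eigenvalues]{Sharp thresholds for positive eigenvalues of Schr\"odinger operators with and without magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lower the energy threshold of Avramska-Lukarska, Hundertmark and Kova\v{r}\'{\i}k above which a magnetic Schr\"odinger operator in $\R^d$, $d\ge2$, has no eigenvalues, under the same quadratic form hypotheses. Without magnetic field the new threshold is optimal in every dimension. In particular, if $\limsup|x||V(x)|\le\omega$, then Kato's bound $\omega^2$ can be replaced by $4\omega^2/\pi^2$, with no symmetry assumption on $V$. In the plane the threshold is also optimal for arbitrary bounds on the magnetic field and on the virial, provided there is no Kato-type term. The main tool is a sharp inequality for the total variation of the squared modulus of a bandlimited function.
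\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and description of main results}

Potentials of size $|x|^{-1}$ are the borderline case for positive eigenvalues of $-\Delta+V$. Kato \cite{kato} showed that if
\begin{equation}\label{kato}
\limsup_{|x|\to\infty}|x|\,|V(x)|\le\omega ,
\end{equation}
then no eigenvalue exceeds $\omega^2$. Simon \cite{s1} and Agmon \cite{ag} allowed an additional part of $V$ whose virial $x\cdot\nabla V$ is bounded above. Froese, Herbst and M.~and T.~Hoffmann-Ostenhof \cite{fh,fhhh} introduced the method of weighted virial identities. Rough potentials were treated with Carleman estimates by Ionescu and Jerison \cite{ij} and by Koch and Tataru \cite{kt}.

Avramska-Lukarska, Hundertmark and Kova\v{r}\'{\i}k \cite{ahk} obtained a gauge invariant theorem for
\[
H=(P-A)^2+V,\qquad P=-i\nabla,\qquad V=V_1+V_2 .
\]
Let $B=dA$ and $\B(x)=B(x)[x]$. Suppose that $V$ vanishes at infinity, and that $\beta,\omega_1,\omega_2\ge0$ bound $|\B|$, $|xV_1|$ and $x\cdot\nabla V_2$ from above at infinity, in the sense of quadratic forms. They proved that $H$ has no eigenvalue above
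\begin{equation}\label{old}
\Lambda=\tfrac14\Big(\beta+\omega_1+\sqrt{(\beta+\omega_1)^2+2\omega_2}\Big)^2 .
\end{equation}
In this paper we show that \eqref{old} is not optimal whenever $\omega_1>0$, and we find the optimal threshold in two regimes.

\subsection{The method}
In the virial identity, $V_1$ enters through the integral of $|x|V_1\re(\bar u\,\partial_ru)$. Estimating $\int|\re(\bar u\,\partial_ru)|$ by the Cauchy--Schwarz inequality gives Kato's constant. For a standing wave in one dimension this loses the factor $2/\pi$, the mean of $|\sin|$. In higher dimensions the restriction of an eigenfunction to a ray solves no useful ordinary differential equation. We use only that, far out and at energy $k^2$, its radial frequencies lie essentially in $[-k,k]$. Lemma \ref{lem-band} shows that this already gives the factor $2/\pi$. A second gain comes from the fact that $\B$ acts only on the tangential momentum and $V_1$ only on the radial one.

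\subsection{A typical result}
\begin{theorem}[Simple version]\label{thm-simple}
Let $d\ge2$ and let $V$ be real, bounded and satisfy \eqref{kato}. Then $-\Delta+V$ has no eigenvalue larger than $4\omega^2/\pi^2$. Every $E\in(0,4\omega^2/\pi^2]$ is an eigenvalue for some smooth such $V$.
\end{theorem}

This is the case $B=0$, $V_2=0$ of the next two theorems.

\subsection{Full quadratic form version}
Define
\begin{gather}
b=\max_{0\le t\le1}\Big[\beta\sqrt{1-t^2}+\omega_1\min\Big\{t,\ \frac{2(2+t^2)}{3\pi}\Big\}\Big],\label{b}\\
\Lambda_*=\Lambda_*(\beta,\omega_1,\omega_2)=\tfrac14\Big(b+\sqrt{b^2+2\omega_2}\Big)^2 .\label{new}
\end{gather}
Then $b=2\omega_1/\pi$ if $\beta=0$, and $b=\beta$ if $\omega_1=0$. For $\omega_1>0$ we have
\begin{equation}\label{b-upper}
b\le\min\Big\{\sqrt{\beta^2+\omega_1^2},\ \ \frac{2\omega_1}{\pi}+\frac{3\pi\beta^2}{8\omega_1}\Big\}
\end{equation}
and $b<\beta+\omega_1$, hence $\Lambda_*<\Lambda$.

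\begin{theorem}\label{thm-main}
Let $d\ge2$ and let Assumptions \ref{ass1}--\ref{ass3} hold. Then $H$ has no eigenvalue in $(\Lambda_*,\infty)$. If an eigenfunction $\psi\ne0$ with eigenvalue $E$ satisfies $e^{\mu|x|}\psi\in L^2$ for some $\mu>0$, then $E+\mu^2\le\Lambda_*(\beta,0,\omega_2)$.
\end{theorem}

The second assertion is the corresponding statement of \cite{ahk} with $\omega_1$ removed altogether.

\begin{theorem}\label{thm-ex}
Let $\beta,\omega_1,\omega_2\ge0$. Suppose that either
\begin{enumerate}
\item[(a)] $\beta=0$ or $d$ is even, and $\beta^2<E\le\beta^2+\Lambda_*(0,\omega_1,\omega_2)$; or
\item[(b)] $d=2$ and $0<E\le\Lambda_*(\beta,0,\omega_2)$.
\end{enumerate}
Then there are smooth bounded $A,V_1,V_2$ satisfying Assumptions \ref{ass1}--\ref{ass3}, with $V_1,V_2\to0$ at infinity and
\begin{equation}\label{pointwise}
\limsup_{|x|\to\infty}|\B|\le\beta,\qquad \limsup_{|x|\to\infty}|xV_1|\le\omega_1,\qquad \limsup_{|x|\to\infty}x\cdot\nabla V_2\le\omega_2,
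\end{equation}
such that $E$ is an eigenvalue of $H$.
\end{theorem}

Thus the positive energies that can occur as eigenvalues form \emph{exactly} the interval $(0,\Lambda_*]$ if $\beta=0$, in every dimension, and if $\omega_1=0$ and $d=2$.

\begin{remark}
We do not determine the optimal threshold when $\beta\omega_1>0$, nor when $\omega_1=0<\beta$ and $d\ge3$. If $\omega_2=0<\omega_1$ and $d$ is even, the optimal threshold lies between $\beta^2+4\omega_1^2/\pi^2$ and
\[
\Lambda_*=b^2\le\tfrac43\big(\beta^2+4\omega_1^2/\pi^2\big).
\]
The last bound follows from the Cauchy--Schwarz inequality in \eqref{b} and from $1-t^2+\min\{\pi^2t^2/4,(2+t^2)^2/9\}\le4/3$. To check the latter, use the first entry of the minimum for $t^2\le2/9$ and the second otherwise.
\end{remark}

\subsection{Relation to previous works}
In one dimension, and hence for radial potentials, the constant $4\omega^2/\pi^2$ goes back to Halvorsen \cite{hal} and Atkinson and Everitt \cite{ae}; see also Remling \cite{rem}, Liu \cite{liu1} and the account in \cite[Sec.~12]{s2}. These proofs use Pr\"ufer variables of a solution. To our knowledge, Kato's $\omega^2$ has remained the best bound for general potentials obeying \eqref{kato} in $d\ge2$. The later work of Hundertmark and Kova\v{r}\'{\i}k \cite{hk} on Pauli operators has the threshold \eqref{old} as well.

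Our proof of Theorem \ref{thm-main} builds on the framework of \cite{ahk}, from which we quote Propositions \ref{prop-dil} and \ref{prop-fh}. The proof of Lemma \ref{lem-band} borrows the idea of averaging over a Pr\"ufer angle from the one-dimensional theory. We have not found that lemma in the literature.

Theorem \ref{thm-ex}(a) adapts the feedback construction described in \cite{liu1}. For $\omega_2=0$, attainment of the endpoint on the half-line is due to Liu, see the introduction of \cite{liu2}; a block construction similar to ours appears in \cite{cll}. The examples of Miller and Simon \cite{ms} show that \eqref{old} is sharp for $d=2$ and $V=0$. Theorem \ref{thm-ex}(b) extends this to $\omega_2>0$ with non-radial fields. The idea of switching between angular modes where one dominates the other is taken from Meshkov \cite{me}.

\subsection{Organization of the paper}
Section \ref{sec-set} contains the hypotheses and the quoted results. The inequality for bandlimited functions is proved in Section \ref{sec-band} and carried over to $\R^d$ in Section \ref{sec-shell}. Theorems \ref{thm-main} and \ref{thm-ex} are proved in Sections \ref{sec-abs} and \ref{sec-ex}.

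\section{Magnetic Schr\"odinger operators and the virial identity}\label{sec-set}

We write $r=|x|$, $\la x\ra=(1+r^2)^{1/2}$, and $\|\cdot\|$ for the $L^2$ norm. We work in the Poincar\'e gauge
\[
A(x)=\int_0^1\B(tx)\,dt,\qquad x\cdot A=x\cdot\B=0 .
\]
Put $\Pi=P-A$. Let $\h$ be the domain of $\Pi$, with norm $\|u\|_\h^2=\|\Pi u\|^2+\|u\|^2$, and let $\|\cdot\|_*$ be the dual norm. The space $C_0^\infty(\R^d)$ is dense in $\h$. In this gauge $\partial_ru=ir^{-1}x\cdot\Pi u$ is, up to the factor $i$, the radial component of $\Pi u$. A sequence of functions \emph{escapes to infinity} if the distance of their supports from the origin tends to infinity.

\subsection{Hypotheses}
The following are the hypotheses of \cite{ahk}, whose arXiv numbering we use. The third enters the proof of \cite[Thm.~4.8]{ahk} through \cite[Lem.~3.18]{ahk}.

\begin{assumption}\label{ass1}
For all $R>0$ we have $\int_{r<R}r^{2-d}\log^2(R/r)|\B|^2dx<\infty$, so that $A\in L^2_{\rm loc}$. The real potential $V=V_1+V_2\in L^1_{\rm loc}$ is form bounded with respect to $\Pi^2$ with relative bound less than one. The functions $|\B|^2$, $V_1$, $|xV_1|^2$ and the distribution $x\cdot\nabla V_2$ are form bounded with respect to $\Pi^2$.
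\end{assumption}

\begin{assumption}\label{ass2}
For every $\eps>0$ there is $R$ such that all $u\in\h$ supported in $\{r\ge R\}$ satisfy $|\la u,Vu\ra|+|\la u,V_1u\ra|\le\eps\|u\|_\h^2$ and
\begin{gather*}
\|\B u\|^2\le\beta^2\|u\|^2+\eps\|u\|_\h^2,\qquad
\|xV_1u\|^2\le\omega_1^2\|u\|^2+\eps\|u\|_\h^2,\\
\la u,x\cdot\nabla V_2\,u\ra\le\omega_2\|u\|^2+\eps\|u\|_\h^2 .
\end{gather*}
\end{assumption}

\begin{assumption}\label{ass3}
There are $\alpha_1,\alpha_2,\alpha_3>0$ with $\alpha_1+\alpha_2+d\alpha_3<1$ such that the quantities $\|\B u\|^2+\|xV_1u\|^2$, $\la u,x\cdot\nabla V_2\,u\ra$ and $|\la u,V_1u\ra|$ are at most $\alpha\|\Pi u\|^2+C\|u\|^2$ for all $u\in\h$, with $\alpha=\alpha_1^2/4$, $\alpha_2$ and $\alpha_3$, respectively.
\end{assumption}

The operator $H$ is the form sum of $\Pi^2$ and $V$. The virial of $V_1$ is understood by integration by parts:
\begin{equation}\label{vir1}
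\la u,x\cdot\nabla V_1\,u\ra=-d\la u,V_1u\ra-2\int rV_1\re(\bar u\,\partial_ru)\,dx .
\end{equation}

\subsection{Dilations and weighted eigenfunctions}
Let $(U_tu)(x)=e^{dt/2}u(e^tx)$. Then $U_t=e^{itD}$ with $iD=r\partial_r+d/2$.

\begin{proposition}[{\cite[Prop.~3.3, Lem.~3.4]{ahk}}]\label{prop-dil}
The space $\h$ is invariant under $U_t$, and $\|\Pi U_tu-U_t\Pi u\|\le C|t|\,\|u\|_\h$ for $|t|\le1$.
\end{proposition}

\begin{proposition}[{\cite[Thms.~3.8, 4.8 and Lems.~3.15, 4.2, 4.4, 4.6]{ahk}}]\label{prop-fh}
Let $H\psi=E\psi$ with $\psi\ne0$. Then $\mu_*=\sup\{\mu\ge0:e^{\mu|x|}\psi\in L^2\}$ is finite. Choose $\mu_n\searrow\mu_*$ and $\eps_n\searrow0$ such that $\|e^{F_n}\psi\|\to\infty$, where $F_n=\mu_n\eps_n^{-1}(1-e^{-\eps_n\la x\ra})$. Put
\[
g_n=\mu_n\la x\ra^{-1}e^{-\eps_n\la x\ra},\qquad \varphi_n=e^{F_n}\psi/\|e^{F_n}\psi\| .
\]
Then, as $n\to\infty$,
\begin{enumerate}
\item[(i)] $\|\Pi\varphi_n\|^2\to E+\mu_*^2$, and $\|\xi\varphi_n\|_\h\to0$ for every $\xi\in C_0^\infty(\R^d)$;
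\item[(ii)] if $\mu_*>0$, then $\la\varphi_n,\eps_n\la x\ra\varphi_n\ra\to0$;
\item[(iii)] $2\|\Pi\varphi_n\|^2+4\|\sqrt{g_n}D\varphi_n\|^2\le2|\la\B\varphi_n,\Pi\varphi_n\ra|+\la\varphi_n,x\cdot\nabla V\varphi_n\ra+o(1)$.
\end{enumerate}
\end{proposition}

\section{An inequality for bandlimited functions}\label{sec-band}

\begin{lemma}\label{lem-band}
Let $u\in L^2(\R)$ have Fourier transform supported in $[-K,K]$. Then
\begin{equation}\label{band}
\int_\R|\re(\bar uu')|\le\frac2{3\pi}\big(2K\|u\|^2+K^{-1}\|u'\|^2\big)\le\frac{2K}\pi\|u\|^2 .
\end{equation}
\end{lemma}

Slowly modulated multiples of $\cos Kx$ show that the constant $2/\pi$ cannot be lowered.

\begin{proof}
The second inequality is Plancherel's theorem. For the first, we may rescale so that $K=1$. Treating real and imaginary parts separately, we may also assume that $u$ is real and not identically zero. Then $u$ is entire, and all its derivatives are in $L^2$ and tend to zero at infinity. Write
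\[
u=\varrho\cos\theta,\qquad u'=-\varrho\sin\theta,\qquad v=u+u'' ,
\]
with $\varrho\ge0$. Off the discrete set $\{\varrho=0\}$ we have $\varrho'=-v\sin\theta$ and $\varrho\theta'=\varrho-v\cos\theta$. If $G$ is $C^1$ and $2\pi$-periodic and $p\in\{1,2\}$, then $\varrho^pG(\theta)$ is a locally Lipschitz function of $(u,u')$. Hence it is locally absolutely continuous on $\R$, and
\begin{equation}\label{prufer}
\big(\varrho^pG(\theta)\big)'=\varrho^pG'(\theta)-v\varrho^{p-1}\big(pG(\theta)\sin\theta+G'(\theta)\cos\theta\big).
\end{equation}
Let $s$ be the odd periodic primitive of
\[
s'(\theta)=\tfrac12|\sin2\theta|-\frac1\pi=-\frac2\pi\sum_{m\ge1}\frac{\cos4m\theta}{4m^2-1}.
\]
Integrating \eqref{prufer} with $p=2$ and $G=s$ gives
\[
\mathcal E:=\int|uu'|-\frac1\pi\big(\|u\|^2+\|u'\|^2\big)=\int\varrho^2s'(\theta)=\int v\varrho\,h_0(\theta),
\]
where $h_0=2s\sin\theta+s'\cos\theta$. Multiplying out the Fourier series shows that $h_0$ is the case $j=0$ of
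\[
h_j(\theta)=-\frac1\pi\sum_{n\ge1}\frac{\cos\big((2n+1)\theta-j\pi/2\big)}{n(n+1)(2n+1)^j}.
\]
The essential point is that $h_0$ contains no first harmonic. We have $h_{j+1}'=h_j$ and $|h_j|\le3^{-j}/\pi$. Put
\[
I_j=\int v^{(j)}\varrho\,h_j(\theta),\qquad \Phi_j=h_{j+1}\sin\theta+h_j\cos\theta .
\]
Multiply \eqref{prufer}, with $p=1$ and $G=h_{j+1}$, by $v^{(j)}$ and integrate by parts. This gives $I_j=\int vv^{(j)}\Phi_j(\theta)-I_{j+1}$. Since $v$ is bandlimited, $\|v^{(j)}\|\le\|v'\|$ for $j\ge1$. Hence $I_j\to0$ and
\begin{equation}\label{series}
\mathcal E\le\|v\|^2\max\Phi_0+\|v\|\,\|v'\|\sum_{j\ge1}\max|\Phi_j| .
\end{equation}
Collecting Fourier coefficients, we find
\[
\pi\Phi_0=\cos2\theta-4\sum_{n\ge1}\frac{\cos2n\theta}{4n^2-1}=\pi|\sin\theta|-1-2\sin^2\theta\le\frac{\pi^2}8-1<\frac14 .
\]
Moreover, $|\cos\alpha\cos\theta+l^{-1}\sin\alpha\sin\theta|\le1$ for all real $\alpha$ and $l\ge1$. Therefore
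\[
\pi\sum_{j\ge1}\max|\Phi_j|\le\sum_{n\ge1}\frac1{n(n+1)}\sum_{j\ge1}(2n+1)^{-j}=\sum_{n\ge1}\frac1{2n^2(n+1)}=\frac12\Big(\frac{\pi^2}6-1\Big)<\frac13 .
\]
Inserting both bounds in \eqref{series}, we obtain
\[
\pi\mathcal E\le\tfrac14\|v\|^2+\tfrac13\|v\|\,\|v'\|\le\tfrac13\big(\|v\|^2+\|v'\|^2\big)\le\tfrac13\big(\|u\|^2-\|u'\|^2\big).
\]
The last step is Plancherel's theorem together with $(1-\xi^2)^2(1+\xi^2)\le1-\xi^2$ on $[-1,1]$. By the definition of $\mathcal E$, this is \eqref{band}.
\end{proof}

\section{Dilations and approximate eigenfunctions}\label{sec-shell}

Fix $k>0$. For $u\in\h$ put
\[
\T(u)=\int|xV_1|\,|\re(\bar u\,\partial_ru)|\,dx,\qquad
\G(u)=\frac2{3\pi}\big(2k\|u\|^2+k^{-1}\|\partial_ru\|^2\big).
\]
Both are continuous on $\h$, and $\T(u)\le\|xV_1u\|\,\|\partial_ru\|\lesssim\|u\|_\h^2$. The aim of this section is the following bound.

\begin{proposition}\label{prop-key}
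Let $(u_n)$ be bounded in $\h$, escape to infinity, and satisfy $\|(\Pi^2-k^2)u_n\|_*\to0$. Then
\[
\limsup_{n\to\infty}\big(\T(u_n)-\omega_1\G(u_n)\big)\le0 .
\]
\end{proposition}

We need two lemmas.

\subsection{Radial frequencies on thin shells}
Call a sequence \emph{thin} if its $n$th term is supported in $\{|r-R_n|\le\delta_nR_n\}$, where $R_n\to\infty$ and $\delta_n\to0$. Put $D_n=D/R_n$. Compactly supported elements of $\h$ lie in the domain of $D$, and for a thin sequence $(v_n)$ bounded in $\h$ we have
\begin{equation}\label{Dn}
\|iD_nv_n-\partial_rv_n\|\to0 .
\end{equation}

\begin{lemma}\label{lem-freq}
Let $(u_n)$ be as in Proposition \ref{prop-key} and thin. Let $\nu_n$ be the spectral measure of $D_n$ in the state $u_n$. Then $\int_{|\xi|>K}(1+\xi^2)\,d\nu_n(\xi)\to0$ for every $K>k$.
\end{lemma}

\begin{proof}
Fourier transforms of real even functions in $C_0^\infty(\R)$ are uniformly dense in the real even continuous functions vanishing at infinity. So for $0<\delta<1/2$ there is such an $f\in C_0^\infty(\R)$ for which $m(\xi)=1-\int f(s)e^{is\xi}ds$ satisfies $|m|\le\delta$ on $[-k,k]$ and $|m|\ge1/2$ for $|\xi|\ge K$. By Proposition \ref{prop-dil}, the self-adjoint operators
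\[
M_n=m(D_n)=1-\int f(s)\,U_{s/R_n}\,ds
\]
are uniformly bounded on $\h$, and $\|\Pi M_n-M_n\Pi\|_{\h\to L^2}=O(R_n^{-1})$. Testing $(\Pi^2-k^2)u_n$ with $M_n^2u_n$ yields
\[
\|\Pi M_nu_n\|^2=\la\Pi M_n^2u_n,\Pi u_n\ra+o(1)=k^2\|M_nu_n\|^2+o(1).
\]
Since $f$ has compact support, $(M_nu_n)$ is thin with the same radii $R_n$. By \eqref{Dn}, $\|D_nM_nu_n\|\le\|\Pi M_nu_n\|+o(1)$. Hence $\int(\xi^2-k^2)m^2d\nu_n\le o(1)$, and so
\[
\frac14\int_{|\xi|>K}(\xi^2-k^2)\,d\nu_n\le k^2\delta^2\|u_n\|^2+o(1).
\]
Let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Using the form bound on $xV_1$}
The next lemma would be obvious if $|xV_1|$ were bounded pointwise.

\begin{lemma}\label{lem-form}
Let $(u_n)$ and $(w_n)$ be bounded in $\h$ and escape to infinity. Then
\[
\int|xV_1|\,|\re(\bar u_nw_n)|\le\omega_1\int|\re(\bar u_nw_n)|+o(1).
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$. For $u,w\in\h$ put $q=\re(\bar uw)$, $N=|u|^2+|w|^2$ and $\chi=(\delta^2+q^2/N^2)^{1/4}$, with $\chi=0$ where $N=0$. The pair $(\chi u,\chi w)$ is a Lipschitz function of $(u,w)$. If $u,w\in C_0^\infty$, the identity $\nabla(\bar uw)=i(\bar u\,\Pi w-\overline{\Pi u}\,w)$ gives
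\[
|\nabla q|+|\nabla N|\lesssim N^{1/2}\big(|\Pi u|+|\Pi w|\big).
\]
Hence $|\nabla\chi|\le C_\delta N^{-1/2}(|\Pi u|+|\Pi w|)$ where $N>0$, and
\[
\|\chi u\|_\h+\|\chi w\|_\h\le C_\delta\big(\|u\|_\h+\|w\|_\h\big).
\]
This extends to all $u,w\in\h$ by density and weak compactness.

Now take $u=u_n$ and $w=w_n$. For $f=\chi u_n$ and $f=\chi w_n$, Assumption \ref{ass2} gives
\[
\int|xV_1|\,|f|^2\le\|xV_1f\|\,\|f\|\le\omega_1\|f\|^2+o(1).
\]
Add the two bounds, use $|q|\le\chi^2N\le|q|+\delta N$, and let $\delta\to0$ after $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-key}]
\emph{Step 1: thin sequences.} Consider the unitary map from $L^2(\R^d)$ to $L^2(\R\times\mathbb S^{d-1})$ that sends $u$ to
\[
(s,\vartheta)\mapsto R_n^{-1/2}e^{ds/(2R_n)}u(e^{s/R_n}\vartheta).
\]
It turns $iD_n$ into $\partial_s$ and preserves integrals of the form $\int|\re(\bar uw)|$. Let $K>k$ and $v_n=1_{[-K,K]}(D_n)u_n$. Applying Lemma \ref{lem-band} for almost every $\vartheta$ gives
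\[
\int|\re(\bar v_n\,iD_nv_n)|\le\frac2{3\pi}\big(2K\|v_n\|^2+K^{-1}\|D_nv_n\|^2\big).
\]
By Lemma \ref{lem-freq} and \eqref{Dn}, $v_n-u_n\to0$ and $iD_nv_n-\partial_ru_n\to0$ in $L^2$. As $K>k$ is arbitrary,
\begin{equation}\label{unweighted}
\int|\re(\bar u_n\partial_ru_n)|\le\G(u_n)+o(1).
\end{equation}
For $0<h<1$ put $w_n=h^{-1}(U_{h/R_n}-1)u_n$. For fixed $h$ this sequence is bounded in $\h$ and escapes to infinity. Since
\[
|h^{-1}(e^{ih\xi}-1)-i\xi|\le\min\{h\xi^2,2|\xi|\},
\]
Lemma \ref{lem-freq} and \eqref{Dn} give $\limsup\|w_n-\partial_ru_n\|\le Ch$, with $C$ independent of $h$. The norms $\|xV_1u_n\|$ are bounded. Lemma \ref{lem-form} and \eqref{unweighted} therefore show that $\limsup(\T(u_n)-\omega_1\G(u_n))\le C'h$. Let $h\to0$.

\emph{Step 2: a uniform bound on shells.} Let $\Sigma_j=\{|\sqrt r-j|\le1\}$. We claim that for every $\eps>0$ there is $J$ such that
\begin{equation}\label{uniform}
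\T(u)\le\omega_1\G(u)+\eps\|u\|_\h^2+J\|(\Pi^2-k^2)u\|_*^2
\end{equation}
for all $j\ge J$ and all $u\in\h$ supported in $\Sigma_j$. Otherwise we could pick for each $J=n$ a counterexample $u_n$ with $\|u_n\|_\h=1$. This sequence is thin. Since $\T(u_n)$ is bounded, $\|(\Pi^2-k^2)u_n\|_*\to0$. This contradicts Step 1.

\emph{Step 3: summation.} Choose a real $\chi\in C_0^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\chi(t-j)^2=1$, and put $\chi_j(x)=\chi(\sqrt r-j)$. Let $u\in\h$ be supported in $\{r\ge R\}$ with $R\ge9$. Below, $j$ runs over the indices $j\ge\sqrt R-1$, for which $|\nabla\chi_j|\lesssim R^{-1/2}$. From $\sum\chi_j^2=1$ and $\sum\chi_j\nabla\chi_j=0$ on the support of $u$ we get
\begin{gather*}
\T(u)\le\sum_j\T(\chi_ju),\qquad \sum_j\|\chi_ju\|_\h^2\lesssim\|u\|_\h^2,\\
\sum_j\G(\chi_ju)\le\G(u)+CR^{-1}\|u\|^2 .
\end{gather*}
For any finite family $v_j\in\h$, the function $v=\sum\chi_jv_j$ satisfies $\|v\|_\h^2\lesssim\sum\|v_j\|_\h^2$. By the product rule and the bounded overlap of the shells,
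\[
\Big|\sum_j\la\Pi v_j,\Pi(\chi_ju)\ra-\la\Pi v,\Pi u\ra\Big|\lesssim R^{-1/2}\|u\|_\h\Big(\sum_j\|v_j\|_\h^2\Big)^{1/2}.
\]
By duality,
\[
\sum_j\|(\Pi^2-k^2)\chi_ju\|_*^2\lesssim\|(\Pi^2-k^2)u\|_*^2+R^{-1}\|u\|_\h^2 .
\]
Apply \eqref{uniform} to each $\chi_ju_n$, sum over $j$, and let $n\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Absence of positive eigenvalues}\label{sec-abs}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $H\psi=E\psi$ with $\psi\ne0$, and use the notation of Proposition \ref{prop-fh}. By (i) we may put $k=(E+\mu_*^2)^{1/2}\ge0$. Also by (i), cutting off $\varphi_n$ on balls whose radii grow slowly enough gives a sequence $(u_n)$ that escapes to infinity and satisfies $\|u_n-\varphi_n\|_\h\to0$. Thus Assumption \ref{ass2} yields $\la\varphi_n,V_1\varphi_n\ra\to0$ and
\begin{gather*}
\|\B\varphi_n\|\le\beta+o(1),\qquad\|xV_1\varphi_n\|\le\omega_1+o(1),\\
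\la\varphi_n,x\cdot\nabla V_2\,\varphi_n\ra\le\omega_2+o(1).
\end{gather*}
Passing to a subsequence, we may assume that $\|\partial_r\varphi_n\|\to kt$ with $t\in[0,1]$. Since $x\cdot\B=0$, only the tangential part of $\Pi\varphi_n$ contributes to $\la\B\varphi_n,\Pi\varphi_n\ra$. Its norm tends to $k\sqrt{1-t^2}$. Hence (iii) and \eqref{vir1} give
\begin{equation}\label{master}
2k^2+4\|\sqrt{g_n}D\varphi_n\|^2\le2\beta k\sqrt{1-t^2}+2\T(\varphi_n)+\omega_2+o(1).
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\T(\varphi_n)\le\omega_1kt+o(1).
\end{equation}

\emph{Case $\mu_*>0$.} We show that $\partial_r\varphi_n\to0$. By \eqref{master} and the boundedness of $g_n$, the integrals $\int g_nr^2|\partial_r\varphi_n|^2$ are bounded. Fix $R\ge1$ and split $\R^d$ into three regions.

On $\{r\le R\}$, $\partial_r\varphi_n$ tends to zero in $L^2$ by (i). On $\{r\ge R,\ \eps_n\la x\ra\le2\}$ we have $g_nr^2\gtrsim R$, so this region contributes $O(1/R)$ to $\|\partial_r\varphi_n\|^2$. For the remaining region let $\zeta_n=\zeta(\eps_n\la x\ra)$, where $\zeta$ is smooth, $0\le\zeta\le1$, $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Testing the eigenvalue equation with $\zeta_n^2e^{2F_n}\psi$ and using that $V$ has relative form bound less than one, we get
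\[
\|\Pi(\zeta_n\varphi_n)\|^2\lesssim\|\zeta_n\varphi_n\|^2+\|(\nabla\zeta_n)\varphi_n\|^2\lesssim\la\varphi_n,\eps_n\la x\ra\varphi_n\ra+\eps_n^2 .
\]
This tends to zero by (ii). As $R$ is arbitrary, $kt=0$.

Now \eqref{master} and \eqref{CS} give $2k^2\le2\beta k+\omega_2$, that is, $E+\mu_*^2\le\Lambda_*(\beta,0,\omega_2)$. This proves the second assertion. Since $b\ge\beta$, it also gives $E\le\Lambda_*$ in this case.

\emph{Case $\mu_*=0$.} We may assume that $E=k^2>0$. Testing the eigenvalue equation with $e^{F_n}v$, $v\in\h$, gives
\[
\la(\Pi-i\nabla F_n)v,(\Pi+i\nabla F_n)\varphi_n\ra+\la v,V\varphi_n\ra=k^2\la v,\varphi_n\ra .
\]
Here $|\nabla F_n|\le\mu_n\to0$. Moreover $\|Vu_n\|_*\to0$: cut off $v$ far from the origin without changing it on the support of $u_n$, and polarize the bound on $V$ in Assumption \ref{ass2}. It follows that $\|(\Pi^2-k^2)u_n\|_*\to0$. By Proposition \ref{prop-key},
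\[
\T(\varphi_n)=\T(u_n)+o(1)\le\omega_1k\,\frac{2(2+t^2)}{3\pi}+o(1).
\]
Together with \eqref{master}, \eqref{CS} and \eqref{b}, this gives $2k^2\le2bk+\omega_2$. That is, $E\le\Lambda_*$.
\end{proof}

\section{Examples}\label{sec-ex}

In both constructions $A$ and $V$ are smooth and bounded. Thus $H$ is essentially self-adjoint on $C_0^\infty(\R^d)$, and every nonzero square integrable solution of the differential equation is an eigenfunction. Also, $A$ is tangential and vanishes near the origin, so it is in the Poincar\'e gauge, with $|\B|=|\partial_r(rA)|$. Fix a smooth function $\zeta_0(r)$ that vanishes near $0$ and equals $1$ for $r\ge1$.

\subsection{Potentials of Wigner--von Neumann type}

\begin{proof}[Proof of Theorem \ref{thm-ex}(a)]
Write $E=\beta^2+\kappa^2$ with $\kappa>0$. The hypothesis on $E$ reads
\begin{equation}\label{gamma}
\frac{2\omega_1}{\pi\kappa}+\frac{\omega_2}{2\kappa^2}\ge1 .
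\end{equation}
If $\beta=0$, let $A=0$. Otherwise let $A=\beta\zeta_0(r)Jx/r$, with $J$ an antisymmetric orthogonal matrix. Then $|\B|=\beta$ for $r\ge1$, and $\Pi^2=-\Delta+|A|^2$ on radial functions. We take
\[
V_1=w_1(r)-\frac{(d-1)(d-3)}{4r^2}\,\zeta_0(r),\qquad V_2=w_2(r),
\]
where $w_1=w_2=0$ up to a large radius $r_1$. Let $\psi=r^{(1-d)/2}f(r)$ be a nonzero real radial solution that is regular at the origin. For $r\ge1$ it satisfies $-f''+wf=\kappa^2f$ with $w=w_1+w_2$. Setting $f=\varrho\sin\theta$ and $f'=\kappa\varrho\cos\theta$, we have
\begin{equation}\label{pr}
\theta'=\kappa-\kappa^{-1}w\sin^2\theta,\qquad(\log\varrho^2)'=\kappa^{-1}w\sin2\theta .
\end{equation}

Choose smooth $\pi$-periodic functions $\sigma_j,\tau_j$, $j\ge1$, that vanish near $\pi/2$ and satisfy $|\sigma_j|\le1$, $|\tau_j|\le\pi/2$ and $\tau_j'\le1$. They can be taken arbitrarily close in $L^1(0,\pi)$ to $\operatorname{sgn}\sin2\theta$ and to $\theta-\pi/2$, respectively. On $[r_j,r_{j+1}]$ put
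\[
w_1=-\Big(1+\frac1j\Big)\frac{\omega_1\sigma_j(\theta)}r,\qquad w_2=\Big(1+\frac1j\Big)\frac{\omega_2\tau_j(\theta)}{\kappa r}.
\]
Then the first equation in \eqref{pr} is a closed equation for $\theta$, and $\theta'=\kappa+O(1/r)\ge\kappa/2$ if $r_1$ is large. We take $r_{j+1}\ge r_j+1$ and $\theta(r_j)\in\pi/2+\pi\mathbb Z$, so that $w_1,w_2$ are smooth.

The means of $|\sin2\theta|$ and $(\theta-\pi/2)\sin2\theta$ over $(0,\pi)$ are $2/\pi$ and $-1/2$. By \eqref{gamma} we can therefore choose $\sigma_j,\tau_j$ so that, on the $j$th interval,
\[
\kappa^{-1}rw\sin2\theta=-\gamma_j+G_j'(\theta),\qquad\gamma_j>1 ,
\]
where $G_j$ is periodic and $G_j,G_j'$ are bounded uniformly in $j$. Since $G_j'(\theta)/r=(G_j(\theta)/(\kappa r))'+O(r^{-2})$, \eqref{pr} gives
\[
\varrho(r)^2\le C\varrho(r_j)^2(r/r_j)^{-\gamma_j}\quad\text{on }[r_j,r_{j+1}],\qquad
\int_{r_j}^{r_{j+1}}\varrho^2\,dr\le\frac{Cr_j\varrho(r_j)^2}{\gamma_j-1}.
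\]
As $\gamma_{j-1}>1$, we can make $r_j\varrho(r_j)^2$ as small as we like by prolonging stage $j-1$. Choose $r_j$, $j\ge2$, inductively so that the last bound is at most $2^{-j}$. Then $\psi\in L^2$.

Finally, $rw_2'=(1+1/j)\omega_2\kappa^{-1}\tau_j'(\theta)\theta'-w_2\le\omega_2+o(1)$, so \eqref{pointwise} holds. Since $\int_0^\pi|\tau_j'|\le2\pi$, the integrals of $|rw_2'|$ over unit intervals are uniformly bounded. The one-dimensional Sobolev inequality along rays shows that $x\cdot\nabla V_2$ is form bounded with relative bound zero. All other functions in Assumptions \ref{ass1} and \ref{ass3} are bounded, so the assumptions hold.
\end{proof}

\subsection{A sequence of magnetic traps in the plane}
The idea is to place thin annular traps at radii tending to infinity. Each supports a mode of high angular momentum, and inside each trap we reduce the amplitude of a radial background wave.

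\begin{proof}[Proof of Theorem \ref{thm-ex}(b)]
Let $E=k^2$ with $k>0$, and let $\beta_0=\min\{\beta,k\}$. The hypothesis on $E$ gives $0\le2k(k-\beta_0)\le\omega_2$. We use polar coordinates $(r,\theta)$, write $e_\theta$ for the angular unit vector, and take $V_1=0$.

\emph{Step 1: the traps.} Fix smooth functions $\eta,\chi,s$ on $\R$ with the following properties:
\begin{itemize}
\item $\eta$ is supported in $(-5,5)$, $\eta(t)=t$ on $[-2,2]$, and $|\eta'|\le1$;
\item $\chi$ is supported in $(-2,2)$, $\chi=1$ on $[-1,1]$, and $t\chi'(t)\le0$;
\item $s\ge0$, $s=0$ for $|t|\le1/4$, and $s=1$ for $|t|\ge1/2$.
\end{itemize}
For $n\ge n_0$, with $n_0$ large, put $m=m_n=2^n$, $R=R_n=m/k$ and $t=(r-R)/\sqrt R$. On the disjoint annuli $|t|\le5$ define
\begin{gather*}
\phi=\beta_0\sqrt R\,\eta(t),\qquad p=\frac{m+\phi}r,\qquad S=S_n=4s(t)\log R,\\
U=\chi(t)(k^2-p^2)+(S')^2-S'' ,
\end{gather*}
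where primes on $S$ are derivatives in $r$. Put $\phi=U=0$ elsewhere.

For $|t|\le2$ we have $p=\beta_0+(k-\beta_0)R/r$. Hence $k^2-p^2=O(R^{-1/2})$, $t(k^2-p^2)\ge0$, and $r(k^2-p^2)'=2k(k-\beta_0)+o(1)$. The term containing $\chi'$ contributes a bounded nonpositive amount to $rU'$. The terms containing $S$ contribute $O(R^{-1/2}\log^2R)$. Thus
\begin{equation}\label{U}
U=O(R^{-1/2}),\qquad rU'=O(1),\qquad rU'\le\omega_2+o(1),\qquad|\phi'|\le\beta .
\end{equation}
Let $A_0=-r^{-1}\phi\,e_\theta$, $\Pi_0=P-A_0$ and $H_0=\Pi_0^2+U+\zeta_0/(4r^2)$. For $r\ge1$, the function $r^{-1/2}f(r)e^{il\theta}$ solves $H_0\psi=k^2\psi$ if and only if
\begin{equation}\label{mode}
f''=\big(r^{-2}(l+\phi)^2+U-k^2\big)f .
\end{equation}
By construction, $f=e^{-S}$ solves \eqref{mode} with $l=m$ on $|t|\le1$.

\emph{Step 2: the background wave.} Let $r^{-1/2}f_0(r)$ be a nonzero real radial solution of $H_0\psi=k^2\psi$ that is regular at the origin. For $l=0$, the coefficient $Q$ in \eqref{mode} tends to $-k^2$, and $\int_1^\infty|Q'|\,dr\lesssim\sum R_n^{-1/2}<\infty$. Since $(f_0'^2-Qf_0^2)'=-Q'f_0^2$, the quantity $f_0^2+f_0'^2$ lies between two positive constants for $r\ge1$. All derivatives of $f_0$ are bounded there. Hence we can choose intervals of a fixed positive length
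\[
I_n^-\subset\{-1<t<-\tfrac12\},\qquad I_n^+\subset\{\tfrac12<t<1\}
\]
on which $|f_0|$ is bounded below, uniformly in $n$. Let $I_n^0=[R_n,R_n+1]$.

Let $c(r)$ be a smooth function that is locally constant off the intervals $I_n^0$ and passes from $R_n^{-3}$ to $R_{n+1}^{-3}$ in the interior of $I_n^0$, with all derivatives $O(R_n^{-3})$. Let $\zeta_n(r)$ be a smooth cutoff that rises from $0$ to $1$ in the interior of $I_n^-$, equals $1$ between $I_n^-$ and $I_n^+$, and falls to $0$ in the interior of $I_n^+$. We take its derivatives bounded uniformly in $n$. Define
\[
\psi=r^{-1/2}\Big(c(r)f_0(r)+\sum_{n\ge n_0}R_n^{-1}\zeta_n(r)\,e^{-S_n(r)}e^{im_n\theta}\Big).
\]
This function is smooth and nonzero, and $\|\psi\|^2\lesssim1+\sum(R_n^{-5}+R_n^{-3/2})<\infty$. It solves $H_0\psi=k^2\psi$ except on the annuli $r\in I_n^\pm$ and $r\in I_n^0$.

\emph{Step 3: absorbing the errors.} On each of these annuli,
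\[
\psi=r^{-1/2}\big(f(r)e^{il\theta}+g(r)e^{il'\theta}\big),\qquad\{l,l'\}=\{0,m\},
\]
where $f,g$ are real and $f$ solves \eqref{mode}. Moreover, for a suitable $N>0$, we have $|f|\gtrsim N$, all derivatives of $f$ of order $\ge0$ are $O(N)$, and those of $g$ are $O(NR^{-2})$. Indeed, on $I_n^\pm$ take $f=cf_0$, $g=R^{-5}\zeta_n$ and $N=R^{-3}$. On $I_n^0$ take $f=N=R^{-1}$ and $g=cf_0$. In particular $|\psi|\gtrsim NR^{-1/2}$, and
\[
(H_0-k^2)\psi=r^{-1/2}y(r)e^{il'\theta}=:Y .
\]
Here $y$ is real, is supported in the interior of the interval, and is $O(NR^{-2})$ together with all its derivatives. Define a real tangential field $a$ and a function $W$ on the annulus by
\begin{gather*}
a=\frac{f\,y\cos((l'-l)\theta)}{(l'-l)|\psi|^2}\,e_\theta,\\
W=-\psi^{-1}\big(Y-2a\cdot\Pi_0\psi+i(\dv a)\psi+|a|^2\psi\big).
\end{gather*}
Both are smooth and supported in the interior of the annulus, and they are chosen so that
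\[
\big((\Pi_0-a)^2+U+\zeta_0/(4r^2)+W\big)\psi=k^2\psi .
\]
The function $W$ is real. Indeed, $\im(\bar\psi\,\Pi_0\psi)=-\frac12\nabla|\psi|^2$ gives
\[
-|\psi|^2\im W=\im(\bar\psi Y)+\dv(|\psi|^2a),
\]
and the two terms on the right are $\pm r^{-1}fy\sin((l'-l)\theta)$ with opposite signs. Since $|l'-l|=kR$, the Cartesian derivatives of $e^{il\theta}$ and $e^{il'\theta}$ are bounded on the annulus, as are those of $A_0$. Hence $a$, $W$ and their first derivatives are $O(R^{-2})$.

Let $A$ be the sum of $A_0$ and all the fields $a$. Let $V=V_2$ be the sum of $U+\zeta_0/(4r^2)$ and all the functions $W$. Then $H\psi=k^2\psi$ on $\R^2$. The corrections change $\B$ and $x\cdot\nabla V$ by $O(1/r)$. By \eqref{U}, these two quantities are bounded, $V\to0$, and \eqref{pointwise} holds. Thus Assumptions \ref{ass1}--\ref{ass3} are satisfied.
\end{proof}

\end{document}
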